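\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mm}{\mathcal{M}^-}
\newcommand{\Mp}{\mathcal{M}^+}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Partial regularity of the free boundary]{Partial regularity of the free boundary in the fully nonlinear parabolic quenching problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for almost every member of an increasing family of positive data, the free boundary in the fully nonlinear parabolic quenching problem is a $C^{1+\vartheta,\frac{1+\vartheta}{2}}$ hypersurface outside a closed set of parabolic dimension at most $n+1-\sigma$, with $\sigma>0$ universal. For autonomous equations, the same holds for every solution that evolves monotonically in time. The operator need not be convex or differentiable, and every exponent $0<\gamma<2$ is allowed. No monotonicity formula is available. The proof rests instead on a comparison principle for Lipschitz deformations of solutions, which is valid at arbitrary free boundary points.
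\end{abstract}

\maketitle

\section{Introduction}

A reactant that diffuses through a porous catalyst and is consumed at the rate $u^{\gamma-1}$, with $\gamma<2$, can be exhausted in finite time. A dead core $\{u=0\}$ then forms, and the central question about the model is whether the moving interface $\Gamma=\partial\{u>0\}$ is a regular surface. The singular range $0<\gamma<1$ is the quenching, or Alt--Phillips, problem \cite{AP}, and $\gamma=1$ is the obstacle problem.

We address this question for the nonvariational problem
\begin{equation}\label{E}
\left\{
\begin{array}{ccl}
F(x,t,D^2u)-\partial_tu=\gamma u^{\gamma-1} & \text{in} & \{u>0\},\\
|\nabla u|=0 & \text{on} & \{u=0\},
\end{array}\right.
\end{equation}
where $0<\gamma<2$ and $F$ is uniformly elliptic, positively homogeneous, and Lipschitz in $(x,t)$. This includes linear operators in nondivergence form and the Pucci, Bellman and Isaacs operators. Take any positive continuous function $g$ on the parabolic boundary of a cylinder, and let $u^s$ be any solution with data $g+s$, $0\le s\le1$. Our main result, Theorem \ref{main}, is that for all $s$ outside a set of Hausdorff dimension less than one, the free boundary of $u^s$ is of class $C^{1+\vartheta,\frac{1+\vartheta}{2}}$ away from a closed set $\Sing(u^s)$ with
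\begin{equation}\label{dim}
\dim_{\rm par}\Sing(u^s)\le n+1-\sigma .
\end{equation}
Here $\sigma,\vartheta>0$ depend only on $n$, $\gamma$ and the ellipticity constants, and $n+1$ is the parabolic dimension of a moving interface. For almost every $s$ and almost every time, the interface has locally finite area and is a $C^{1,\vartheta}$ hypersurface outside a set of dimension at most $n-1-\sigma$. If $F$ does not depend on $t$ and the solution is monotone in time, as in the classical catalysis problem with constant data, no perturbation is needed (Corollary \ref{monotone}). Along the way, we show that flat free boundaries of arbitrary solutions are regular (Theorem \ref{flat}).

For the Laplacian, the stationary theory goes back to \cite{AP}; flat viscosity solutions are treated in \cite{DSS}. For the heat operator, Weiss estimated the dimension of $\Gamma$ when $\gamma>2/3$ and studied its regularity when $\gamma>1$ \cite{We1,We2}. In the full range $0<\gamma<1$, Audrito and Sanz-Perela \cite{AS} obtained a monotonicity formula and proved that $\Gamma$ is Lebesgue null. The singular fully nonlinear problem was studied in \cite{AT} in the elliptic case, and by Ara\'ujo, S\'a and Urbano \cite{ASU} in the parabolic case. The paper \cite{ASU}, which is our starting point, gives almost optimal estimates for the solution as a step towards the study of $\Gamma$. The optimal growth rate is due to Kim and Urbano \cite{KU1,KU2}. For convex operators, regularity results for $\Gamma$ are available in the obstacle problem \cite{FS,AK} and in the elliptic case with $\gamma>1$ \cite{WY}. Zahl \cite{Z} recently removed convexity for flat stationary solutions, with $F$ smooth and $\gamma>2/3$, and singled out singular sets and nonsmooth homogeneous operators as open directions. We know of no earlier regularity theorem in the literature for the moving free boundary with $0<\gamma<1$ in several space dimensions, even for the heat operator.

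The idea that ordered solutions separate faster than linearly at singular points underlies the generic regularity theorems in \cite{FRS,CMS,FY1,FY2}. Those arguments start from a monotonicity formula, homogeneous blow-ups and a known partial regularity theory. We have none of these, and we do not analyse singular blow-ups at all. Instead, we show that if the separation rate of an ordered family fails to improve from one scale to the next, then the family contains a flat solution. The main tool is Lemma \ref{nocontact}: multiplying a solution by $\mu>1$ creates enough room to deform it by any vector field with Lipschitz constant small compared with $\mu-1$. This replaces Caffarelli's sup-convolutions of variable radius \cite{C}, and it requires no information on $\Gamma$. The same lemma drives our version of De Silva's improvement of flatness \cite{DS}. The constant $\sigma$ comes from compactness and is not explicit.

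Section \ref{s2} contains the assumptions and definitions. Sections \ref{s3} and \ref{s4} collect estimates for solutions, and section \ref{s5} proves the comparison principle. Flat free boundaries are the subject of section \ref{s6}. In section \ref{s7} we improve the separation rate, and in section \ref{s8} we state and prove the main results.

\section{Notation, assumptions and definitions}\label{s2}

Points are written $X=(x,t)\in\R^{n+1}$, with $x=(x',x_n)$, and $k\in\R^n$ is identified with $(k,0)$. The Euclidean distance is $|X-Y|$. The parabolic distance is $d((x,t),(y,\tau))=\max\{|x-y|,|t-\tau|^{1/2}\}$, and $[h]$ is the Lipschitz constant of $h$ for $d$. We use the cylinders
$$Q_r(X)=B_r(x)\times(t-r^2,t+r^2),\qquad G_r(X)=B_r(x)\times(t-r^2,t],$$
omit the centre when it is the origin, and put $Q_r^+=Q_r\cap\{x_n\ge0\}$. We write $\dim_{\rm par}E\le k$ if every compact subset of $E$ is covered by $O(r^{-k})$ cylinders of radius $r$ as $r\to0$. The closure of $\{w>0\}$ is $\spt w$.

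Let $\mathcal M^\pm$ be the Pucci operators with constants $0<\lambda\le\Lambda$. We assume the following, for all points $X,Y$ and symmetric matrices $M,N$.

\begin{description}
\item[A1] $\Mm(N)\le F(X,M+N)-F(X,M)\le\Mp(N)$.
\item[A2] $|F(X,M)-F(Y,M)|\le\kappa|X-Y|\,\|M\|$.
\item[A3] $F(X,\tau M)=\tau F(X,M)$ for $\tau\ge0$.
\end{description}

These are the hypotheses of \cite{ASU}, with continuity of the coefficients strengthened to Lipschitz continuity. We denote by $\|F_1-F_2\|$ the supremum of $|F_1(X,M)-F_2(X,M)|$ over $\|M\|\le1$ and $X$ in the domain under consideration. Constants depending only on $n,\lambda,\Lambda,\gamma$ are called universal.

\begin{definition}
A \emph{solution} in an open set is a continuous $u\ge0$ that satisfies the equation in \eqref{E} in the viscosity sense in $\{u>0\}$, and such that $u(x,t_0)=o(|x-x_0|)$ whenever $u(x_0,t_0)=0$. Its free boundary is $\Gamma(u)=\partial\{u>0\}$.
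\end{definition}

The limiting solutions of \cite{ASU} are of this kind; see also Remark \ref{existence}. Set
$$\alpha=\frac{\gamma}{2-\gamma},\qquad\beta=1+\alpha,\qquad w=\frac{\beta}{\sqrt2}\,u^{1/\beta}.$$
We call $w$ the pressure of $u$. In $\{w>0\}$ it satisfies
\begin{equation}\label{W}
F\left(X,D^2w+\alpha w^{-1}\nabla w\otimes\nabla w\right)-\partial_tw=\alpha w^{-1},
\end{equation}
or equivalently
\begin{equation}\label{V}
F(X,D^2w^\beta)-\partial_tw^\beta=\alpha\beta\,w^{\alpha-1}.
\end{equation}
For $0<r\le1$, the rescaling $w_{X_0,r}(x,t)=r^{-1}w(x_0+rx,t_0+r^2t)$ solves an equation of the same form, with $\kappa r$ in place of $\kappa$. For $L\ge1$, let $\cS_L(U)$ be the class of pressures in $U$ with $[w]\le L$ whose operator has $\kappa\le1$.

\begin{definition}
A point $X_0\in\Gamma(u)$ is \emph{regular} if $w_{X_0,r}\to(p\cdot x)_+$ locally uniformly as $r\to0$, for some $p$ with $F(X_0,p\otimes p)=1$. The remaining points of $\Gamma(u)$ form $\Sing(u)$.
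\end{definition}

We use the standard theory of uniformly parabolic equations: the weak Harnack inequality, the local maximum principle and the H\"older estimates \cite{W1,IS}, the interior gradient estimate \cite{W2}, and the theorem of sums \cite[Theorem 8.3]{CIL}. Recall that viscosity inequalities remain valid when the test function touches only in a backward cylinder.

\section{Estimates in the positivity set}\label{s3}

We begin with nondegeneracy.

\begin{lemma}\label{nondeg}
There is a universal $c_0\in(0,1)$ such that, if $w$ is a pressure near $\overline{G_r(X_0)}$ and $X_0\in\spt w$, then
$$\sup_{G_r(X_0)}w^2\ge w(X_0)^2+c_0^2r^2.$$
\end{lemma}

\begin{proof}
By continuity we may assume $w(X_0)>0$, and we take $X_0=0$. Where it is positive, $V=w^2$ solves
$$F\Big(X,D^2V+\frac{\alpha-1}{2V}\nabla V\otimes\nabla V\Big)-\partial_tV=2\alpha.$$
The maximum of $V-c_0^2(|x|^2-t)$ over $\overline{G_r}$ is positive. If it were attained in $G_r$, then $V>c_0^2|x|^2$ at that point, and the equation would give $2\alpha\le c_0^2(2n\Lambda+2\Lambda|\alpha-1|+1)$. For small $c_0$ it is therefore attained on the parabolic boundary, where $|x|^2-t\ge r^2$.
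\end{proof}

In particular, if pressures $w_j$ converge locally uniformly to $w$, then limits of points of $\spt w_j$ lie in $\spt w$.

Since $F$ is not convex, we have no bound on the Hessian with which to compare solutions of nearby equations. The following substitute uses the matrix inequality of Ishii and Lions \cite{IL}.

\begin{lemma}\label{diff}
For $i=1,2$, let $v_i$ solve $F_i(X,D^2v_i)-\partial_tv_i=f_i$ in $Q_1$, with $\kappa\le1$. Assume that $v_i,f_i$ are continuous and $A$-Lipschitz in $x$, and that $\|F_1-F_2\|\le\delta\le\delta_0$. Then there are continuous functions $V^\pm$ in $Q_{3/4}$ such that $|V^\pm-(v_2-v_1)|\le C\delta$ and
$$\Mm(D^2V^-)-\partial_tV^-\le f_2-f_1+C\delta,\qquad \Mp(D^2V^+)-\partial_tV^+\ge f_2-f_1-C\delta .$$
The constants $\delta_0>0$ and $C$ depend only on $A$ and $\lambda$.
\end{lemma}

\begin{proof}
By symmetry it suffices to construct $V^-$, and by stability we may assume $\delta>0$. Let
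$$V^-(x,t)=\min_y\Big\{v_2(y,t)+\frac{|x-y|^2}{2\delta}\Big\}-v_1(x,t).$$
Minimisers satisfy $|x-y|\le2A\delta$, and $|V^--(v_2-v_1)|\le A^2\delta$. Suppose $\varphi$ touches $V^-$ from below at $(x,t)$, and let $y$ be a minimiser. The theorem of sums, applied to $v_1+\varphi$ and $v_2$, gives $a\in\R$ and matrices $P,N$ with
$$F_1(x,t,P-D^2\varphi)-a+\partial_t\varphi\ge f_1(x,t),\qquad F_2(y,t,N)-a\le f_2(y,t),$$
and $P\xi\cdot\xi-N\zeta\cdot\zeta\le3|\xi-\zeta|^2/\delta$ for all $\xi,\zeta$. Thus $P\le N$. Put $T=\tr(N-P)$ and $C_1=1+2A$. Subtracting the two inequalities,
$$\Mm(D^2\varphi)-\partial_t\varphi\le(f_2-f_1)(x,t)+2A^2\delta+C_1\delta\|N\|-\lambda T.$$
Taking $\xi=(1\pm s)\zeta$, with $0<s\le1$, and using $P\ge N-TI$, we find $s\|N\|\le4T+3s^2/\delta$. The choice $s=4C_1\delta/\lambda$ yields $C_1\delta\|N\|\le\lambda T+C\delta$.
\end{proof}

\begin{corollary}\label{harnack}
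Let $w_1,w_2\in\cS_L(Q_1)$ have operators $F_1,F_2$, and assume $A^{-1}\le w_1\le w_2\le A$. For every compact $K\subset B_{1/2}\times(-1/4,0)$,
$$\sup_K\,(w_2-w_1)\le C\big((w_2-w_1)(0)+\|F_1-F_2\|\big),$$
where $C$ depends only on $K$, $A$, $L$ and universal quantities.
\end{corollary}

\begin{proof}
We may assume that $\delta=\|F_1-F_2\|$ is small. Apply Lemma \ref{diff} to $v_i=w_i^\beta$, noting that $|f_2-f_1|\le C(v_2-v_1)$ by \eqref{V}. The weak Harnack inequality for $V^-+C\delta\ge0$ bounds a small integral power of $v_2-v_1$ near $K$. The local maximum principle for $V^+$ then bounds its supremum.
\end{proof}

\begin{corollary}\label{timelip}
A solution with $A^{-1}\le u\le A$ in a cylinder is locally Lipschitz there in the Euclidean metric, with bounds independent of $u$.
\end{corollary}

\begin{proof}
By \cite{W2}, $u$ is locally Lipschitz in $x$ and H\"older in $t$. Let $D_\tau=u(x,t+\tau)-u(x,t)$ for small $\tau>0$. Apply Lemma \ref{diff}, with $\delta=\kappa\tau$, to the rescalings $r^{-1}u(x_0+rx,t_0+r^2t)$ of $u$ and of its translate. The weak Harnack inequality gives
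$$\osc_{G_{cr}(X_0)}D_\tau\le(1-c)\osc_{G_r(X_0)}D_\tau+Cr\,(\|D_\tau\|_\infty+\tau).$$
Hence an interior H\"older norm of $D_\tau$ is bounded by $C(\|D_\tau\|_\infty+\tau)$. The iteration on incremental quotients in \cite[Lemma 5.6 and Corollary 5.7]{CC} now gives Lipschitz continuity in $t$ after finitely many steps.
\end{proof}

\section{Optimal regularity and existence of solutions}\label{s4}

We need the pressure to be Lipschitz for every solution and every $\gamma\in(0,2)$, with a universal constant near the free boundary. The argument is the Ishii--Lions method, used for limiting solutions in \cite{ASU,KU1}. Since we will divide $w$ by large constants, we allow the right-hand side of \eqref{W} to be $b/w$, with $0\le b\le\alpha$.

\begin{lemma}\label{hopf}
In this setting, if $w(0)=0$ and $w\ge p\cdot x-A(|x|^2-t)$ in some $G_r$, with $A>0$, then $\lambda|p|^2<9$.
\end{lemma}

\begin{proof}
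Suppose not. Let $\psi=l+Kl^2-A(|x|^2-t)$, where $l=p\cdot x/2$. Choose $K$ large and then $r$ small, so that in $\overline{G_r}$
$$\Mm(D^2\psi)-\partial_t\psi>0,\qquad\lambda|\nabla\psi|^2\ge1,\qquad K|l|<1.$$
On $\{\psi\ge0\}\setminus\{0\}$ we have $l>0$, and so $w-\psi\ge l-Kl^2>0$.

For $\iota>0$, let $\Psi'=(\iota^2+\beta^2\Psi^\gamma)^{1/2}$ and $\Psi(0)=0$. Then $\Psi''=\alpha\beta\Psi^{\gamma-1}$, and $\Psi^{-1}(w^\beta)\to w$ uniformly as $\iota\to0$. For small $\iota$, the function $\psi-\Psi^{-1}(w^\beta)$ is negative on the parabolic boundary of $G_r$ and vanishes at the origin. It thus attains its maximum $m\ge0$ at some $Z\in G_r$, where $\Psi((\psi-m)_+)$ touches $w^\beta$ from below. If $w(Z)>0$, the equation gives
$$\Psi''\ge\Psi'\,(\Mm(D^2\psi)-\partial_t\psi)+\lambda|\nabla\psi|^2\Psi''>\Psi''.$$
If $w(Z)=0$, then $w^\beta\ge\iota(\psi-\psi(Z))_+$, which contradicts $\nabla u(Z)=0$.
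\end{proof}

\begin{proposition}\label{lip}
Let $w$ be a pressure and $\kappa\le1$.
\begin{enumerate}
\item[(a)] If $w$ is defined in $Q_2$, then $[w]_{Q_{1/2}}\le C(1+\sup_{Q_2}w)$, with $C$ universal.
\item[(b)] There is a universal $L_0$ and, for each $N$, a radius $\rho\in(0,1)$, such that $[w]_{Q_1}\le N$ and $w(0)\le\rho$ imply $[w]_{Q_\rho}\le L_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), divide $w$ by $1+\sup w$, so that $0\le w\le1$.

\emph{Regularity in space.} Let $\omega(s)=s-s^{3/2}/3$ and $X_0\in Q_1$. We claim that, for a large universal $L$,
$$w(x,t)-w(y,t)-L\omega(|x-y|)-16|X-X_0|^2\le0$$
whenever $|x-x_0|,|y-x_0|,|t-t_0|\le1/2$. Otherwise there is a positive maximum at $X=(x,t)$, $Y=(y,t)$. With $s=|x-y|>0$, we have $w(X)>w(Y)$ and
$$1\ge w(X)\ge\tfrac23Ls+16|X-X_0|^2,$$
so the maximum is interior. Put $p=L\omega'(s)(x-y)/s$ and $q=32(x-x_0)$. Then $L/2\le|p|\le L$ and $|q|\le8\sqrt{w(X)}$.

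By Corollary \ref{timelip}, $w(x,\cdot)$ is Lipschitz near $t$. If $w(Y)=0$, maximality would therefore give the hypothesis of Lemma \ref{hopf} at $Y$, with slope $p$. Hence $w(Y)>0$ for large $L$. The theorem of sums gives $a\in\R$ and $P\le N$, with $\|N\|\le CL/s$ and $\tr(N-P)\ge Ls^{-1/2}/2$, such that
\begin{align*}
F\Big(X,P+32I+\alpha\frac{(p+q)\otimes(p+q)}{w(X)}\Big)-a-32(t-t_0)&\ge\frac b{w(X)},\\
F\Big(Y,N+\alpha\frac{p\otimes p}{w(Y)}\Big)-a&\le\frac b{w(Y)}.
\end{align*}
Since $\alpha\lambda|p|^2\ge b$, the second inequality persists with $w(X)$ in place of $w(Y)$. Subtracting,
$$\frac{\lambda L}{2\sqrt s}\le C+C\frac{|p||q|+|q|^2}{w(X)}+s\Big(\|N\|+\frac{\alpha|p|^2}{w(X)}\Big)\le C\big(L+\sqrt{L/s}\big).$$
As $s\le3/(2L)$, this gives $\lambda\le CL^{-1/2}$, which is false for large $L$. So $w$ is $L$-Lipschitz in $x$ in $Q_1$.

\emph{Regularity in time.} For $X_0\in Q_{1/2}$ and $r\le1/2$, let
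$$\chi=Lr+L|x-x_0|^2/r+A(t-t_0)/r\quad\text{in }\overline{B_r(x_0)}\times[t_0,t_0+r^2].$$
We claim that $w<w(X_0)+\chi$, and also that $w>w(X_0)-\chi$ provided $w(X_0)\ge(2L+A+1)r$. Both hold at $t=t_0$. A first contact cannot occur on the lateral boundary, where $\chi$ has slope $2L$. At any other contact point $w\ge r$, and the equation gives $A\le CL^2$. The claim follows for large $A$. Hence $|w(x_0,t_0+r^2)-w(X_0)|\le Cr$, and (a) is proved.

\emph{The universal bound.} By iteration, (b) follows once we find universal $\theta$ and $L_0$ such that $[w]_{Q_1}\le N$, $N\ge L_0$ and $w(0)\le\theta$ imply $[w]_{Q_\theta}\le N/2$. Suppose this fails for $w_j$, with $\theta_j\to0$ and $N_j\to\infty$. A subsequence of $(w_j)_{0,2\theta_j}/N_j$ converges in $\R^{n+1}$ to some $\hat w$ with $[\hat w]\le1$ and $\hat w(0)=0$. The function $v=\hat w^\beta$ satisfies
$$\Mm(D^2v)\le\partial_tv\le\Mp(D^2v)\quad\text{in }\{v>0\}.$$

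Assume $v(x_1,t_1)>0$ with $t_1<0$. Consider the tube $|x-tx_1/t_1|\le r$, $t_1\le t\le0$, with $r$ so small that $v>0$ on its base. For $1<k<\beta$ and $A$ large, $e^{-At}(r^2-|x-tx_1/t_1|^2)^k$ is a subsolution for $\Mm-\partial_t$ in the tube. A small multiple of it lies below $v$ up to the first time at which $v$ has a zero in the tube, and such a time exists because $v(0)=0$. That zero must be on the lateral boundary, and $v$ grows from it at least like the $k$-th power of the distance. This contradicts $[\hat w]\le1$.

Hence $v=0$ for $t\le0$. Since $v$ is a subsolution for $\Mp-\partial_t$ in the whole space, comparison with $\eps e^{At}(1+|x|^2)^\beta$ gives $v\equiv0$. Now (a) yields $[w_j]_{Q_{\theta_j}}=o(N_j)$, a contradiction.
\end{proof}

\begin{remark}\label{existence}
Let $\Omega$ be bounded and satisfy an exterior ball condition, and let $g>0$ be continuous on the parabolic boundary of $\Omega\times(0,T)$. A solution with data $g$ is obtained by the penalisation of \cite{ASU}. One replaces $\gamma u^{\gamma-1}$ by $\mathcal B_\eps(u)u^{\gamma-1}$, where $\mathcal B_\eps$ increases smoothly from $0$ to $\gamma$ on $[\eps,2\eps]$. The penalised solutions are positive. The proof of (a) applies to them, since it works equally when $b$ is a nondecreasing function of $w$. Their limits are therefore solutions.

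The data are attained. The $F$-caloric extension of $g$ is an upper barrier. Lower barriers for the pressure are $(a-A|x-x_0|^2-Bt)_+$, for $t\le a/2B$ and $B\gg A\gg1$, at initial points, and $(a-A\chi(x)-B(t-t_0)^2)_+$, for $A\gg B\gg1$, at lateral points. Here $\chi$ is the radial barrier of an exterior ball, with $\Mp(D^2\chi)\le-1$ and $\nabla\chi\ne0$.
\end{remark}

\section{A comparison principle for deformed solutions}\label{s5}

Given pressures $w_1,w_2$, a number $\mu>1$ and an $\R^n$-valued field $h$, put
$$W(X)=\mu\,w_1(X+h(X)).$$
We call $X$ a \emph{contact point} if $X+h(X)\in\spt w_1$ and $W(X)\ge w_2(X)$. This is a closed condition, and $W\le w_2$ wherever it fails. So if $h$ varies continuously with a parameter on a compact set, starting without contact, then either there is never contact, or there is a first parameter with contact, and for that parameter $W\le w_2$.

\begin{lemma}\label{nocontact}
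There is $\eta>0$, depending only on $L$ and universal quantities, with the following property. Let $0<r\le1$ and $1<\mu\le2$. Suppose that $w_1(\cdot+h(X_0))$ and $w_2$ belong to $\cS_L(Q_{2r}(X_0))$, with operators $F_1$ and $F_2$. If $W\le w_2$ in $G_r(X_0)$ and
\begin{equation}\label{small}
[h]_{G_r(X_0)}+\|F_1-F_2\|\le\eta\,(\mu-1)\min\Big\{1,\frac r{w_2(X_0)}\Big\},
\end{equation}
then $X_0$ is not a contact point.
\end{lemma}

\begin{proof}
Translate so that $X_0=0$ and $h(0)=0$, and set $\nu_0=4L/c_0$.

\emph{Step 1: a gain at positive points.} Let $\mu\le\nu\le\nu_0$, $z=w_2(Z)>0$ and $0<\rho\le z/(4L\nu_0)$, with $G_\rho(Z)\subset G_r$. We claim that there are $\eta',c>0$ such that the conditions
$$\nu w_1(\cdot+h)\le w_2\ \text{ in }G_\rho(Z),\qquad[h]+\|F_1-F_2\|\le\eta'(\nu-1)\rho/z$$
imply
\begin{equation}\label{gain}
\nu w_1(Z+h(Z))\le z-c(\nu-1)\rho^2/z .
\end{equation}

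We freeze the field. Let $a_1,a_2$ be the rescalings of $\nu w_1(\cdot+h(Z))$ and $w_2$ at $Z$, at scale $\rho$. Put $H=z/\rho$ and $\eps=(\nu-1)/H\le1$. We may assume $a_1(0)\ge H/2$, and then $H/4\le a_i\le2H$ in $Q_1$. The functions $v_i=a_i^\beta/(\beta H^\alpha)$ have bounded Lipschitz constants. By \eqref{V}, their right-hand sides are
$$f_1=\nu^2\alpha H^{-\alpha}a_1^{\alpha-1},\qquad f_2=\alpha H^{-\alpha}a_2^{\alpha-1},$$
so $f_2-f_1\le-c_1\eps+C|v_2-v_1|$. Also $a_1\le a_2+\nu L[h]$ in $G_1$. The function $V=V^-$ of Lemma \ref{diff} therefore satisfies, in $\overline{G_{1/2}}$,
$$V\ge-C\eta'\eps,\qquad\Mm(D^2V)-\partial_tV\le-c_1\eps+C|V|+C\eta'\eps.$$

Take $\eta'\ll c_2\ll c_1$, and suppose $V(0)\le c_2\eps/8$. Then $V+c_2\eps(|x|^2-t)$ attains its minimum over $\overline{G_{1/2}}$ off the parabolic boundary, at a point where $|V|\le c_2\eps$. There the viscosity inequality gives $c_1\le C(c_2+\eta')$, which is false. Hence $(v_2-v_1)(0)\ge c_2\eps/16$, and \eqref{gain} follows.

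\emph{Step 2: conclusion.} Let $\eta=\min\{\eta'/(4L\nu_0),c_0/(2L)\}$. If $z=w_2(0)>0$, apply \eqref{gain} with $Z=0$, $\nu=\mu$ and $\rho=\min\{r,z/(4L\nu_0)\}$ to get $W(0)<w_2(0)$.

It remains to exclude that $w_2(0)=0$ and $0\in\spt w_1$. In that case, let $m(s)\le1$ be the supremum of $W/w_2$ over $G_s\cap\{w_2>0\}$, for $s\le r$. Lemma \ref{nondeg} gives $Y\in\overline{G_{s/2}}$ with $w_1(Y)\ge c_0s/2$. Then $W(Y)\ge c_0s/4$ and $w_2(Y)\le Ls/2$, so
$$m(s)\ge c_0/(2L).$$
On the other hand, let $2s\le r$ and $Z\in G_s$, with $z=w_2(Z)>0$. For $\rho=z/(4L\nu_0)\le s$ we have $G_\rho(Z)\subset G_{2s}$. Thus \eqref{gain} applies with $\nu=\mu/m(2s)\in[\mu,\nu_0]$, and gives
$$m(s)\le\big(1-c'(\mu-1)\big)\,m(2s).$$
Hence $m(s)\to0$ as $s\to0$, a contradiction.
\end{proof}

As a first application, solutions with ordered data separate at a linear rate. Let $\Omega$ be a bounded open set and $\Omega_T=\Omega\times(0,T)$. We consider solutions $u^s\in C(\overline{\Omega_T})$, $0\le s\le1$, whose values $g^s$ on the parabolic boundary $\partial_p\Omega_T$ satisfy, for some $c_*>0$,
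\begin{equation}\label{data}
g^0>0,\qquad g^{s'}-g^s\ge c_*(s'-s)\quad\text{for }s<s'.
\end{equation}
Solutions are not assumed to be unique, and any choice of $u^s$ is allowed.

\begin{proposition}\label{separation}
Under \eqref{data}, for every compact $K\subset\Omega_T$ there is $M$ such that
\begin{equation}\label{sep}
u^s(X)\le u^{s'}(Y)\quad\text{whenever }X,Y\in K\text{ and }s'-s>M|X-Y|.
\end{equation}
\end{proposition}

\begin{proof}
After a dilation, $\kappa\le1$. Given $s<s'$, choose $\mu\in(1,2]$ with $\mu w^s<w^{s'}$ on $\partial_p\Omega_T$. If $\mu w^s$ and $w^{s'}$ had a contact point in $\Omega_T$, they would have an earliest one. This is ruled out by Lemma \ref{nocontact}, with $h=0$ and $F_1=F_2$. Hence $u^s\le u^{s'}$.

It follows that, for small $\rho$, all $u^s$ lie between two positive constants in
$$\mathcal N=\{(x,t)\in\Omega_T:\ \dist(x,\partial\Omega)<\rho\ \text{ or }\ t<\rho\}.$$
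We may assume that $K$ is contained in
$$U=\{x\in\Omega:\dist(x,\partial\Omega)>\rho/2\}\times(\rho/2,T-\rho).$$
By Lemma \ref{diff} with $\delta=0$, the function $V=u^{s'}-u^s$ satisfies $\Mm(D^2V)-\partial_tV\le CV$ in $\mathcal N$. For $(x_0,t_0)\in\partial_pU$, compare it with
$$c(s'-s)e^{-At}\big(\rho^2/16-|x-x_0|^2\big)^2\quad\text{in }B_{\rho/4}(x_0)\times(0,t_0]\subset\mathcal N.$$
We obtain $w^{s'}-w^s\ge c(s'-s)$ on $\partial_pU$. By Corollary \ref{timelip}, for each $B>0$ there is a large $M$ such that
$$(1+B|Z|)\,w^s(\cdot+Z)<w^{s'}\ \text{ on }\partial_pU\qquad\text{if }Z\in\R^{n+1},\ 0<M|Z|<s'-s.$$
The operators of $w^s(\cdot+Z)$ and $w^{s'}$ differ by at most $|Z|$, and all the pressures are uniformly bounded and Lipschitz near $\overline U$. So we can fix $r$ and $B$ such that \eqref{small} holds at every point of $U$, with $h=0$ and $\mu=1+B|Z|$. Again there is no earliest contact point, and $w^s(\cdot+Z)\le w^{s'}$ in $U$.
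\end{proof}

\section{Regularity of flat free boundaries}\label{s6}

We say that a pressure $w$ in $Q_1$ is \emph{$\eps$-flat with slope $p$} if
$$(p\cdot x-\eps)_+\le w\le(p\cdot x+\eps)_+\ \text{ in }Q_1,\qquad F(0,p\otimes p)=1,\qquad\kappa\le\eps^2.$$

\begin{theorem}\label{flat}
There are universal $\eps_0,\vartheta,C>0$ with the following property. If $w$ is $\eps_0$-flat with slope $p$, then for every $Y\in\Gamma\cap Q_{1/2}$ there is $p_Y$, with $|p_Y-p|\le C\eps_0$ and $F(Y,p_Y\otimes p_Y)=1$, such that
\begin{equation}\label{expansion}
\big(p_Y\cdot(x-y)-C\eps_0r^{1+\vartheta}\big)_+\le w\le\big(p_Y\cdot(x-y)+C\eps_0r^{1+\vartheta}\big)_+
\end{equation}
in $Q_r(Y)$, for all $r\le1/2$. In particular, these points are regular, and in $Q_{1/4}$ the set $\{w>0\}$ is the region above a $C^{1+\vartheta,\frac{1+\vartheta}2}$ graph in the direction $p$.
\end{theorem}

By Lemma \ref{nondeg}, pressures converging to $(p\cdot x)_+$ near $\overline{Q_1}$ eventually lie between $(p\cdot x\pm\eps)_+$ in $Q_1$. Thus Theorem \ref{flat} applies near every regular point, and $\Sing(u)$ is relatively closed.

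Since $F$ need not be differentiable, there is no linearised equation. We work with differences of flat solutions instead.

\subsection{Limits of flat solutions}
Fix $L\ge2$, a sequence $\eps_k\to0$, and operators $F_k^0$, independent of $X$, with $F_k^0(e_n\otimes e_n)=1$. A \emph{flat sequence} in $U$ is a sequence $w_k\in\cS_L(U)$ whose operators satisfy $\|F_k-F_k^0\|=o(\eps_k)$, and such that
$$(x_n-B\eps_k)_+\le w_k\le(x_n+B\eps_k)_+$$
for some $B$. Set $v_k=(w_k-x_n)/\eps_k$. For $X\in U\cap\{x_n\ge0\}$, define the relaxed limits
$$\underline v(X)=\liminf_{k\to\infty,\ X_k\to X}v_k(X_k),\qquad\overline v(X)=\limsup_{k\to\infty,\ \spt w_k\ni X_k\to X}v_k(X_k).$$
Then $-B\le\underline v\le\overline v\le B$. Locally in $\{x_n>0\}$, the functions $(w_k^\beta-x_n^\beta)/\eps_k$ are bounded and satisfy both Pucci inequalities with bounded right-hand side. We always pass to a subsequence along which $v_k\to v$ locally uniformly in $\{x_n>0\}$.

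For two flat sequences $w^1_k,w^2_k$ and any $c\in\R$, the function $E=x_n^\alpha(v^2-v^1-c)$ satisfies
\begin{equation}\label{lin}
\Mm(D^2E)-\partial_tE\le\alpha(\alpha-1)x_n^{-2}E\le\Mp(D^2E)-\partial_tE\quad\text{in }\{x_n>0\}.
\end{equation}
For $c=0$, this follows from \eqref{V}, Lemma \ref{diff} and stability. For general $c$, replace $w^1_k$ by $w_k^1(\cdot+c\eps_ke_n)$.

The next lemma plays the role of a boundary condition. For $0<a\le1$, let
$$R_a=\{|x'|\le1,\ 0\le x_n\le a,\ |t|\le1\},$$
and let $\partial^*R_a$ be the part of $R_a$ where $x_n=a$, $|x'|=1$ or $|t|=1$. Put
$$b(X)=x_n-\eta_1(|x'|^2+t^2).$$

\begin{lemma}\label{limitcomp}
There is $\eta_1\in(0,1/4)$, depending only on $L$ and universal quantities, such that the following holds for any two flat sequences in $Q_2$, any $A>0$ and any $c\in\R$. If $\underline v^2-\overline v^1\ge Ab+c$ on $\partial^*R_a$, then
$$\underline v^2-\underline v^1\ge Ab+c\quad\text{and}\quad\overline v^2-\overline v^1\ge Ab+c\quad\text{in }R_a.$$
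\end{lemma}

\begin{proof}
On $K=\{|x'|\le1,|x_n|\le a,|t|\le1\}$, compare $w_k^2$ with $W=\mu_kw_k^1(\cdot+h_\tau)$, where
$$\mu_k=1+A\eps_k,\qquad h_\tau=\eps_k\big(\tau-A\eta_1(|x'|^2+t^2)\big)e_n.$$
For bounded $\tau$,
\begin{equation}\label{Wexp}
(W-x_n)/\eps_k=\mu_kv_k^1(\cdot+h_\tau)+Ab+\tau+o(1).
\end{equation}
By flatness, there is no contact when $\tau$ is a sufficiently negative constant. Fix $c'<c$. It suffices to show that there is no contact for $\tau=c'$ and large $k$. Indeed, in that case $w_k^2\ge W$ in $K$, and $w_k^2(X)>0$ whenever $X+h_{c'}(X)\in\spt w_k^1$. Both conclusions then follow from \eqref{Wexp} as $c'\uparrow c$.

Otherwise, along a subsequence, the first contact occurs for $\tau_k\to\tau_*\le c'$, at points $X_k\to X_*\in R_a$. By \eqref{Wexp}, $\underline v^2-\overline v^1\le Ab+\tau_*$ at $X_*$, so $X_*\notin\partial^*R_a$.

If $X_*\in\{x_n>0\}$, then $Ab+\tau_*$ touches $v^2-v^1$ from below at $X_*$. Use \eqref{lin} with the constant for which $E(X_*)=0$. At $X_*$ we get
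$$0\ge\Mm\big(x_nD^2b+\alpha(e_n\otimes\nabla b+\nabla b\otimes e_n)\big)-x_n\partial_tb\ge2\alpha\lambda-C\eta_1,$$
which is false for small $\eta_1$.

If $X_*\in\{x_n=0\}$, then $X_*$ is interior to $K$ and $w_k^2(X_k)\to0$. We have $[h_{\tau_k}]\le5\eta_1(\mu_k-1)$, and the operators differ by $o(\mu_k-1)$. This contradicts Lemma \ref{nocontact} when $5\eta_1<\eta$.
\end{proof}

\begin{lemma}\label{holder}
For every flat sequence, $\underline v=\overline v=:v$. For two flat sequences in $Q_r$, and $r'<r$,
$$\|v^2-v^1\|_{C^{\vartheta_0,\vartheta_0/2}(Q_{r'}^+)}\le C(r,r')\,\|v^2-v^1\|_{L^\infty(Q_r^+)}.$$
The exponent $\vartheta_0\in(0,1)$ and the constant do not depend on the sequences.
\end{lemma}

\begin{proof}
Assume first that $\underline v^1=\overline v^1$, and put $\underline D=\underline v^2-v^1$ and $\overline D=\overline v^2-v^1$. Flat sequences are preserved by rescaling about points of $\{x_n=0\}$, so suppose that they are defined in $Q_3$. Let $\omega=\sup\overline D-\inf\underline D$, taken over $Q_3^+$, and assume $\omega>0$.

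One of the nonnegative functions $\underline D-\inf\underline D$ and $\sup\overline D-\overline D$ is at least $\omega/2$ at $(e_n,-2)$. Let $a=\eta_1/2$. By \eqref{lin} and the Harnack inequality, that function is at least $c_1\omega$ on $R_a\cap\{x_n=a\}$. It therefore lies above $c_1\omega(b+\eta_1/2)$ on $\partial^*R_a$. By Lemma \ref{limitcomp}, with the sequences exchanged in the second case, it does so in $R_a$. Hence the oscillation over $Q_a^+$ is at most $(1-c_1\eta_1/4)\omega$.

Iterating gives $\underline D=\overline D$, with a H\"older modulus at points of $\{x_n=0\}$. Together with the interior estimates for \eqref{lin}, which allow any constant to be subtracted, this gives the stated bound. Finally, the choice $w_k^1=(x_n)_+$ shows that our initial assumption always holds.
\end{proof}

\subsection{Improvement of flatness}

\begin{lemma}\label{improve}
There are universal $\vartheta\in(0,1/2)$ and $\rho,\eps_1\in(0,1)$ such that, if $0\in\Gamma$ and $w$ is $\eps$-flat with slope $p$, with $\eps\le\eps_1$, then $w_{0,\rho}$ is $\rho^\vartheta\eps$-flat with a slope $p'$ satisfying $|p'-p|\le C\eps$.
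\end{lemma}

\begin{proof}
Consider any sequence $w_k$ as in the statement, with $\eps_k\to0$ and slopes $p_k$. Note that $\Lambda^{-1}\le|p_k|^2\le\lambda^{-1}$. After a rotation and a dilation in $x$, which changes the ellipticity constants by universal factors, $p_k=e_n$. After a universal rescaling, Proposition \ref{lip} shows that $w_k$ is a flat sequence in $Q_2$, with $L$ and $B$ universal and $F_k^0=F_k(0,\cdot)$. Its limit satisfies $v(0)=0$.

Translates of $w_k$ in $(x',t)$ are again flat sequences. So Lemma \ref{holder} applies to the increments of $v$ in these variables. Iterating on incremental quotients, as in \cite[Corollary 5.7]{CC}, we find that $\nabla_{x'}v$ and $\partial_tv$ are universally bounded in $C^{\vartheta_0,\vartheta_0/2}(Q_1^+)$. Let $\xi'=\nabla_{x'}v(0)$.

By ellipticity and the intermediate value theorem, there are universally bounded numbers $\xi_{n,k}$ such that $p_k'=e_n+\eps_k(\xi',\xi_{n,k})$ satisfies $F_k^0(p_k'\otimes p_k')=1$. Along a subsequence, $(p_k'\cdot x)_+$ is a flat sequence with limit $\xi\cdot x$, where $\xi=(\xi',\xi_n)$. Put $D=v-\xi\cdot x$ and $\zeta(x_n)=D(0,x_n,0)$. For $r<1/2$,
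$$|D-\zeta|\le\omega:=Cr^{1+\vartheta_0}\quad\text{in }Q_{2r}^+.$$

Let $D_r(x,t)=D(rx,r^2t)$ and $A=2\omega/\eta_1$. By Lemma \ref{limitcomp}, the minimum of $D_r-Ab$ over $R_1$ is attained on $\partial^*R_1$. At a point with $|x'|=1$ or $|t|=1$, this function is larger than at $(0,x_n,0)$. So the minimum is attained where $x_n=1$, and
$$0=D(0)\ge\zeta(r)-\omega-A.$$
The same argument applies to $-D$. Hence $|\zeta(r)|\le C\omega$, and $|v-\xi\cdot x|\le Cr^{1+\vartheta_0}$ in $\overline{Q_r^+}$.

Since $\underline v=\overline v$, for fixed $r$ and large $k$ we obtain
$$(p_k'\cdot x-2Cr^{1+\vartheta_0}\eps_k)_+\le w_k\le(p_k'\cdot x+2Cr^{1+\vartheta_0}\eps_k)_+\quad\text{in }Q_r.$$
Take $\vartheta=\vartheta_0/2$ and $\rho$ universally small. The rescaled operator has Lipschitz constant at most $\rho\eps_k^2\le(\rho^\vartheta\eps_k)^2$. Undoing the normalisation, the conclusion holds along a subsequence of any given sequence, which proves the lemma.
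\end{proof}

\begin{proof}[Proof of Theorem \ref{flat}]
For $Y\in\Gamma\cap Q_{1/2}$ we have $|p\cdot y|\le\eps_0$ and $|F(Y,p\otimes p)-1|\le C\eps_0^2$. So $w_{Y,1/2}$ is $C\eps_0$-flat with a slope that is a multiple of $p$. Iterating Lemma \ref{improve} gives a geometrically convergent sequence of slopes, and \eqref{expansion} follows. For small $\eps_0$, \eqref{expansion} shows that a line parallel to $p$ meets $\Gamma\cap Q_{1/2}$ at most once, and flatness shows that every such line through $Q_{1/4}$ meets it. By \eqref{expansion} again, near each point the resulting graph differs from an affine function of the space variables by $O(d^{1+\vartheta})$, uniformly. This is the asserted regularity.
\end{proof}

\section{Improved separation estimates}\label{s7}

In this section $L=L_0$ is the universal constant of Proposition \ref{lip}.

\subsection{Pairs with almost minimal separation}
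Suppose that one solution lies above all translates of another by vectors of length $\ell$. We show that, if this cannot be improved at a point where both are small, then they are close to a linear function on a half-space.

\begin{lemma}\label{rigid}
Let $R_j\to\infty$ and $\ell_j,M_j,\kappa_j\to0$. Let $w_j^1,w_j^2\in\cS_L(Q_{R_j})$ have a common operator $F_j$, with Lipschitz constant $\kappa_j$, and let $F_j\to F_\infty$ locally uniformly. Assume that:
\begin{enumerate}
\item[(i)] $w_j^1(X+(k,\tau))\le w_j^2(X)$ whenever both points are in $Q_{R_j}$ and $|k|+M_j|\tau|\le\ell_j$;
\item[(ii)] $w_j^2(0)\to0$, and $w_j^1(k_j,0)>w_j^2(0)$ for some $k_j$ with $|k_j|/\ell_j\to1$.
\end{enumerate}
Then a subsequence of $w_j^1$ converges locally uniformly to a function $w$ such that
$$w=p\cdot x\quad\text{in }\{p\cdot x\ge0,\ t\le0\},\qquad F_\infty(p\otimes p)=1.$$
\end{lemma}

\begin{proof}
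Passing to a subsequence, $w_j^1\to w$ and $e^j=k_j/|k_j|\to e$. Throughout, $j$ is large.

\emph{Step 1: a vertical gap.} Fix $\iota\in(0,1)$ and let $\tilde w=w_j^1(\cdot+(1-\iota)\ell_je^j)$. We claim that, with $c_1$ universal,
\begin{equation}\label{vertical}
w_j^2\ge\tilde w+c_1\iota\ell_j\quad\text{in }\overline{Q_1}\cap\spt\tilde w.
\end{equation}
Put $\ell'=\iota\ell_j/2$. By (i),
\begin{equation}\label{shifts}
\tilde w(\cdot+(k,\tau))\le w_j^2\quad\text{in }Q_2,\qquad\text{for }|k|,|\tau|\le\ell'.
\end{equation}
Let $X\in\overline{Q_1}\cap\spt\tilde w$ and $z=\tilde w(X)\le2L$. If $z\le4L\ell'$, then \eqref{shifts} and Lemma \ref{nondeg} give
$$w_j^2(X)\ge\sqrt{z^2+(c_0\ell')^2}\ge z+c\ell'.$$

If $z>4L\ell'$, let $r=z/(4L)\in(\ell',1/2]$, and suppose $w_j^2(X)\le z+\eps\ell'$ for a fixed $\eps\le1$. Both functions are comparable to $r$ in $Q_r(X)$, and their operators differ by at most $\kappa_j\ell_j=o(\ell')$. By Corollary \ref{harnack},
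$$w_j^2-\tilde w\le C\eps\ell'\quad\text{in }Q'=Q_{r/8}(x,t-r^2/8).$$
By \eqref{shifts}, $\tilde w$ increases by at most $C\eps\ell'$ along any step $(k,\tau)$ as above that starts in $Q'$. Any two points of $Q'$ are joined by at most $Cr/\ell'$ such steps, so $\osc_{Q'}\tilde w\le C\eps r$. But Lemma \ref{nondeg} gives $\osc_{Q'}\tilde w\ge cr$. Thus $\eps$ is universally bounded below, and \eqref{vertical} holds.

\emph{Step 2: almost touching away from the zero set.} With $\eta$ from Lemma \ref{nocontact}, let $z_0=\min\{1/2,c_1\eta/10\}$. We claim that, along a subsequence, there are $Z_j\in\overline{Q_1}$ with
\begin{equation}\label{almost}
w_j^2(Z_j)\ge z_0,\qquad w_j^2(Z_j)-w_j^1(Z_j+\ell_je^j)=o(\ell_j).
\end{equation}
Otherwise there is $m>0$ such that $w_j^2\ge w_j^1(\cdot+\ell_je^j)+m\ell_j$ in $\overline{Q_1}\cap\{w_j^2\ge z_0\}$. Let $\chi=(1-2d(\cdot,0))_+$. For $0\le\tau\le1$, compare $w_j^2$ in $\overline{Q_1}$ with $W=\mu w_j^1(\cdot+h_\tau)$, where
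$$h_\tau=(1-\iota+2\iota\tau\chi)\,\ell_je^j,\qquad\mu=1+5\iota\ell_j/\eta.$$

Since $W\le w_j^1(\cdot+\ell_je^j)+C\iota\ell_j$, we can fix $\iota$, depending on $m$, so that there is no contact where $w_j^2\ge z_0$. There is no contact where $w_j^2<z_0$ and $\tau\chi=0$ either, by \eqref{vertical} and the bound $(\mu-1)z_0<c_1\iota\ell_j$. A first contact would thus occur for some $\tau>0$, at a point of $Q_{1/2}$ where $w_j^2<1/2$. At such a point, the left-hand side of \eqref{small} is at most
$$4\iota\ell_j+2\kappa_j\ell_j\le\eta(\mu-1).$$
Lemma \ref{nocontact}, with $r=1/2$, excludes this. Hence $W\le w_j^2$ for all $\tau$. But $h_\tau(0)=k_j$ for some $\tau\in[0,1]$, and this contradicts (ii).

\emph{Step 3: the limit is one-dimensional.} Let $Z_j\to Z=(x_Z,t_Z)$, so that $w(Z)\ge z_0$. Let $\mathcal O$ be the open set of points $X$ with $t<t_Z$ such that $w>0$ on the segment from $Z$ to $X$. By (i), \eqref{almost} and repeated use of Corollary \ref{harnack} along segments,
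$$0\le w_j^2-w_j^1(\cdot+\ell_je^j)\le o(\ell_j)\quad\text{locally uniformly in }\mathcal O.$$
For fixed $|k|<1$ and $\tau\in\R$, (i) now gives $w_j^1(\cdot+\ell_j(k,\tau))\le w_j^1(\cdot+\ell_je^j)+o(\ell_j)$. Dividing by $\ell_j$, we obtain
$$(k-e)\cdot\nabla w+\tau\,\partial_tw\le0\quad\text{in }\mathcal D'(\mathcal O).$$
Therefore $\partial_tw=0$ and $\nabla w=|\nabla w|e$. So $w$ is locally a nondecreasing function of $x\cdot e$ in $\mathcal O$.

Let $p=e/\sqrt{F_\infty(e\otimes e)}$. By \eqref{V}, locally in $\mathcal O$ we have $w^\beta=\phi(x\cdot e)$, where
$$\phi''=\alpha\beta|p|^2\phi^{\gamma-1}.$$
Take the profile $\phi$ that represents $w^\beta$ in a small backward cylinder at $Z$, and extend it as a solution to its maximal interval of positivity $J$. Uniqueness for this ordinary differential equation, applied along segments from $Z$, shows that $\{x\cdot e\in J,\ t<t_Z\}\subset\mathcal O$ and that $w^\beta=\phi(x\cdot e)$ on this set. Hence $0\le\phi'\le\beta L\phi^{\gamma/2}$ on $J$.

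At the left end of $J$, $\phi$ cannot have a positive limit, by the equation and the maximality of $J$. So $\phi$ and $\phi'$ both tend to zero there, and the first integral $(\phi')^2-\beta^2|p|^2\phi^\gamma$ vanishes. This means that
$$w=p\cdot x-a\quad\text{in }\{p\cdot x\ge a,\ t\le-1\},\qquad|a|=|p\cdot x_Z-w(Z)|\le C.$$

Finally, the hypotheses are invariant under rescaling by any fixed $\rho\in(0,1)$, and $p$ is unchanged. So the same holds for $t\le-\rho^2$, with $|a|\le C\rho$. Let $\rho\to0$.
\end{proof}

\subsection{An alternative for ordered families}\label{s72}
Let $I$ be a bounded interval. Let $w^s\in\cS_L(Q_1)$, $s\in I$, have a common operator and satisfy \eqref{sep} in $Q_1$, with $M\ge1$. Let $\Sigma$ be the union of their singular sets. For $z\ge0$, define
$$S(X,z)=\inf\{s\in I:w^s(X)>z\},\qquad\inf\emptyset:=\sup I.$$
For $s\in I$,
\begin{equation}\label{level}
S(X,z)<s\ \Longrightarrow\ w^s(X)>z\ \Longrightarrow\ S(X,z)\le s.
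\end{equation}
By \eqref{sep}, $S(\cdot,z)$ is $M$-Lipschitz in the Euclidean metric. In particular, $S(\cdot,0)=s$ on the free boundary of $w^s$. For a cylinder $Q$ of radius $r$, let
$$m(Q)=\sup\Big\{\frac{|S(x,t,z)-S(y,t,z)|}{|x-y|}:\ (x,t)\ne(y,t)\text{ in }Q,\ \ 0\le z<r\Big\}.$$
This quantity is monotone under inclusion of cylinders.

\begin{proposition}\label{alternative}
There is a universal $\delta\in(0,1/2)$ with the following property. Let $Q_r(X_0)\subset Q_1$ and $\bar m\ge\max\{m(Q_r(X_0)),Mr/\delta\}$. Then there is a cylinder $Q'\subset Q_{r/(4\sqrt n)}(X_0)$, of radius $\delta r$, such that
$$m(Q')\le(1-\delta)\bar m\qquad\text{or}\qquad Q'\cap\Sigma=\emptyset.$$
\end{proposition}

\begin{proof}
Suppose the statement fails for a sequence of families, with $\delta_j\to0$. Let $R_j=\delta_j^{-1/2}$. Rescale so that $Q_r(X_0)$ becomes $Q_{R_j}$, and multiply the parameter $s$ by a constant so that $\bar m$ becomes $1$. Then $\kappa_j\to0$, and $S$ is $\delta_j$-Lipschitz in time. We may assume $F_j\to F_\infty$. By \eqref{level}, for $X=(x,t)$ and $Y=(y,\tau)$ in $Q_{R_j}$,
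\begin{equation}\label{sep2}
\min\{w_j^s(X),R_j\}\le w_j^{s'}(Y)\quad\text{if }s'-s>|x-y|+\delta_j|t-\tau|.
\end{equation}
For every fixed $Y\in\R^{n+1}$ and large $j$, the cylinder $Q'=Q_{1/R_j}(Y)$ has $m(Q')>1-\delta_j$ and contains a singular point.

\emph{Step 1: a plane through every point.} Given $Y=(y,\tau)$, choose $(x_j,t_j),(y_j,t_j)\in Q'$ and $z_j<1/R_j$ with
$$S(y_j,t_j,z_j)-S(x_j,t_j,z_j)>\ell_j:=(1-\delta_j)|x_j-y_j|.$$
Choose $s_j$ so that $s_j$ and $s_j+\ell_j$ lie strictly between these two values of $S$. Then
$$w_j^{s_j}(x_j,t_j)>z_j\ge w_j^{s_j+\ell_j}(y_j,t_j).$$
In $Q_{R_j/(4L)}(y_j,t_j)$ we have $w_j^{s_j+\ell_j}<R_j$, so the truncation in \eqref{sep2} is inactive for this pair. Lemma \ref{rigid} applies, with origin $(y_j,t_j)$. A subsequence of $w_j^{s_j}$ thus converges to a function equal to $p_Y\cdot(x-y)$ in $\{p_Y\cdot(x-y)\ge0,\ t\le\tau\}$, where $F_\infty(p_Y\otimes p_Y)=1$.

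Do this first for $Y=(0,1)$, obtaining a limit $w_0$ and a slope $p=|p|e$. Then do it for $Y=(ae,1)$, for every rational $a>0$, obtaining $w_a$ and $p_a$ along a single diagonal subsequence. Any two limits of members of the families along this subsequence are ordered.

\emph{Step 2: the limits vanish behind their planes.} We work in $\{t\le1\}$. Since $w_0(ae,0)>0=w_a(ae,0)$, we have $w_a\le w_0$. So $w_a$ vanishes on $\{x\cdot e=0\}$, and this plane does not meet $\{p_a\cdot(x-ae)>0\}$. It follows that $p_a=p$.

In the same way, $w_a\le w_{a'}$ for rational $0\le a'<a$, so $w_a$ vanishes on $\{x\cdot e=a'\}$. By continuity,
$$w_a=|p|\,(x\cdot e-a)_+\quad\text{in }\{x\cdot e\ge0,\ t\le1\}.$$

\emph{Step 3: the contradiction.} Take points $X_j\to(e,0)$ that are singular for members $\hat w_j$ of the families. Along a further subsequence, $\hat w_j\to\hat w$. Then $\hat w(e,0)=0$, and $(e,0)\in\spt\hat w$ by Lemma \ref{nondeg}. The first fact forces $\hat w\le w_a$ for $a<1$, and the second forces $\hat w\ge w_a$ for $a>1$. Hence $\hat w=|p|(x\cdot e-1)_+$ in $Q_1(e,0)$. For large $j$, the rescaling $(\hat w_j)_{X_j,1/2}$ is therefore $\eps_0$-flat with a slope close to $p$. By Theorem \ref{flat}, $X_j$ is regular, a contradiction.
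\end{proof}

\section{Partial regularity of the free boundary}\label{s8}

We first prove a local statement for ordered families. For a set $E$ in space-time, $E_t$ denotes its slice at time $t$.

\begin{theorem}\label{local}
There is a universal $\sigma\in(0,1)$ with the following property. Let $u^s$, $0\le s\le1$, be solutions of \eqref{E} in an open set, satisfying \eqref{sep} on each compact subset.
\begin{enumerate}
\item[(a)] For all $s$ outside a set of Hausdorff dimension at most $1-\sigma$,
$$\dim_{\rm par}\Sing(u^s)\le n+1-\sigma.$$
\item[(b)] For almost every $s$, the following holds for almost every $t$. The interface $\Gamma(u^s)_t$ has locally finite $\mathcal H^{n-1}$ measure, its regular points are dense in it, and $\Sing(u^s)_t$ has Hausdorff dimension at most $n-1-\sigma$ (it is empty if $n=1$).
\end{enumerate}
\end{theorem}

\begin{proof}
By a countable covering, it suffices to work near one point, which we take as the origin. After rescaling, $\kappa\le1$, and Proposition \ref{lip}(a) gives $[w^s]_{Q_1}\le N_0$ for all $s$. Let $\rho$ be given by Proposition \ref{lip}(b). Members with $w^s(0)>\rho$ have no zeros in a fixed neighbourhood of the origin. The other parameters form an interval $I$. Rescaling by $\rho$, we are in the setting of subsection \ref{s72}.

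\emph{Proof of (a).} A parabolic cube of side $\ell$ is a translate $P$ of $[0,\ell)^n\times[0,\ell^2)$. Let $Q(P)$ be the concentric cylinder of radius $r=2\sqrt n\,\ell$, and put
$$\bar m(P)=\max\{m(Q(P)),Mr/\delta\}.$$
Fix an integer $N\ge2/\delta$, and divide $P$ into $N^{n+2}$ cubes $P'$ of side $\ell/N$. For each of them, $Q(P')\subset Q(P)$ and $\bar m(P')\le\bar m(P)$.

Apply Proposition \ref{alternative} to $Q(P)$. The cylinder $Q'$ it provides lies in $P$, and the subcube $P'$ containing the centre of $Q'$ satisfies $Q(P')\subset Q'$. This subcube either misses $\Sigma$ or has $\bar m(P')\le(1-\delta)\bar m(P)$. Hence
$$\sum_{P'\subset P,\ P'\cap\Sigma\ne\emptyset}\bar m(P')\le(N^{n+2}-\delta)\,\bar m(P)=N^{n+2-3\sigma}\,\bar m(P),$$
where the last equality defines $\sigma$. Start with a small cube centred at the origin. Let $\mathcal D_k$ be the set of its subcubes of generation $k$ that meet $\Sigma$, and let $\ell_k$ be their side. Iterating,
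$$\sum_{P\in\mathcal D_k}\bar m(P)\le C\ell_k^{-(n+2)+3\sigma}.$$

The oscillation of $S(\cdot,0)$ on $P\in\mathcal D_k$ is at most $\sqrt n\,\ell_k\bar m(P)+M\ell_k^2$, and $\bar m(P)\ge M\ell_k\ge\ell_k$. So its range lies in a union $J(P)$ of intervals of the grid $\ell_k^2\mathbb Z$, with $|J(P)|\le C\ell_k\bar m(P)$. If $P$ meets $\Sing(u^s)$, then $s\in J(P)$. The counting function $\nu_k(s)=\#\{P\in\mathcal D_k:s\in J(P)\}$ satisfies
$$\int\nu_k(s)\,ds\le C\ell_k^{-(n+1)+3\sigma}.$$
Thus $E_k=\{\nu_k>\ell_k^{-(n+1-\sigma)}\}$ has measure at most $C\ell_k^{2\sigma}$. It is a union of at most $C(\ell_k^2)^{-(1-\sigma)}$ intervals of length $\ell_k^2$, so $\limsup_kE_k$ has Hausdorff dimension at most $1-\sigma$. For every other $s$ and all large $k$, the part of $\Sing(u^s)$ in the initial cube is covered by $\ell_k^{-(n+1-\sigma)}$ cubes of side $\ell_k$.

\emph{Proof of (b).} For $s$ as in (a), the number of these cubes that meet the time slice at $t$ has integral in $t$ at most $\ell_k^{-(n-1-\sigma)}$. The bound on $\Sing(u^s)_t$ follows from the Borel--Cantelli lemma.

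Next, $\Gamma(u^s)$ lies in a level set of the Lipschitz function $S(\cdot,0)$. By the coarea inequality, it has locally finite $\mathcal H^n$ measure for almost every $s$. For such $s$, almost every time slice has locally finite $\mathcal H^{n-1}$ measure.

Finally, consider the pairs $(s,t)$ such that $s$ is a local extreme value of $S(\cdot,t,0)$. They lie on the graphs $s=\max_{\overline B}S(\cdot,t,0)$ and $s=\min_{\overline B}S(\cdot,t,0)$, with $B$ a rational ball, so they form a null set. For any other pair, every ball centred on $\Gamma(u^s)_t$ contains an open set where $u^s(\cdot,t)>0$ and one where $u^s(\cdot,t)=0$, by \eqref{level}. The interface separates these sets, so it has positive $\mathcal H^{n-1}$ measure in the ball. Whenever $\Sing(u^s)_t$ is $\mathcal H^{n-1}$-null, the ball therefore contains regular points.
\end{proof}

\begin{remark}
Let $F$ be independent of $X$, with $F(p\otimes p)=1$. In the family $w^s=(|p\cdot x|+s-1)_+$, the whole free boundary is singular for $s=1$, so exceptional parameters do occur in Theorem \ref{local}. The family $w^s=\sqrt{2\alpha(s-t)_+}$ shows that the bound in (a) cannot be lowered below $n$. For stationary families, the theorem gives the bound $n-1-\sigma$ for the singular set in the elliptic problem.
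\end{remark}

Our main result follows.

\begin{theorem}\label{main}
Let $0<\gamma<2$, let $F$ satisfy {\bf A1}--{\bf A3}, and let $\Omega\subset\R^n$ be bounded and open. Let $u^s\in C(\overline{\Omega_T})$, $0\le s\le1$, be solutions of \eqref{E} whose data satisfy \eqref{data}. Then, for all $s$ outside a set of Hausdorff dimension at most $1-\sigma$, the free boundary $\Gamma(u^s)$ is locally a $C^{1+\vartheta,\frac{1+\vartheta}2}$ graph in a space direction, outside the relatively closed set $\Sing(u^s)$, which satisfies \eqref{dim}. Conclusion {\rm(b)} of Theorem \ref{local} holds as well. The constants $\sigma$ and $\vartheta$ depend only on $n$, $\lambda$, $\Lambda$ and $\gamma$.
\end{theorem}

\begin{proof}
Combine Proposition \ref{separation} with Theorems \ref{flat} and \ref{local}.
\end{proof}

Besides $g^s=g+s$, one may take $g^s=(1+s)g$. By homogeneity, this amounts to keeping the data fixed and varying the constant in front of $u^{\gamma-1}$. So, for any positive continuous datum, partial regularity holds for almost every reaction rate.

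When a solution is monotone in time, its own translates form an ordered family.

\begin{corollary}\label{monotone}
Let $F$ be independent of $t$, and let $\Omega$ be a bounded domain. Let $u\in C(\overline{\Omega_T})$ be a solution that is positive on $\partial_p\Omega_T$ and monotone in $t$, with $u(\cdot,t)\not\equiv u(\cdot,0)$ for every $t>0$. Then $\dim_{\rm par}\Sing(u)\le n+1-\sigma$, and $\Gamma(u)_t$ has the properties in Theorem \ref{local}{\rm(b)} for almost every $t$.
\end{corollary}

\begin{proof}
Let $\mathcal N$ and $U$ be as in the proof of Proposition \ref{separation}, with $\rho$ arbitrarily small. Choose $x_0\in\Omega$ and $0<t_1<t_2<\rho/4$ with $u(x_0,t_1)\ne u(x_0,t_2)$. For small $\tau>0$, the function $D_\tau=|u(x,t+\tau)-u(x,t)|$ is at least $c\tau$ at some point of $\{x_0\}\times[t_1,t_2]$.

By monotonicity and Corollary \ref{harnack}, $D_\tau$ satisfies the Harnack inequality on compact subsets of $\mathcal N$. Every point near $\partial_pU$ is reached from that segment by a path in $\mathcal N$ along which time increases. Hence $D_\tau\ge c'\tau$ in a neighbourhood of $\partial_pU$. For small $\tau_0$ and the appropriate sign, the family $u^s(x,t)=u(x,t\pm\tau_0s)$ satisfies \eqref{data} in $U$. Theorem \ref{main} gives the conclusions for some $s$, and thus for $u$ in a small translate of $U$. Let $\rho$ and $\tau_0$ tend to zero.
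\end{proof}

The corollary applies in particular to the limiting solution with data $g\equiv1$, since the penalised solutions of Remark \ref{existence} are then nonincreasing in time.

\end{document}
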